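\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\mathrm i}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bff}{\mathbf f}
\newcommand{\bm}{\mathbf m}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bet}{\boldsymbol\eta}
\numberwithin{equation}{section}

\begin{document}

\title{Center stable manifolds and asymptotic stability of ground states
for generic nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nonlinear Schr\"odinger equations on $\R^3$, in the energy space and without symmetry. For a residual set of smooth nonlinearities and all but countably many ground states, the solutions that stay near the ground state form a $C^1$ manifold of finite codimension, and each of them splits into a soliton and a free wave. No assumption is made on the linearized spectrum, on the internal modes or on the Fermi Golden Rule.
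\end{abstract}

\section{Introduction}

We study the equation
\begin{align}\label{NLS}
\im\partial_tu=-\Delta u+f(u),\qquad f(u):=g(|u|^2)u,
\end{align}
with data in $H^1=H^1(\R^3,\C)$. The nonlinearity ranges over the Fr\'echet space $\mathcal G$ of real $g\in C^\infty([0,\infty))$ with
\[
g(0)=0,\qquad \sup_{s\geq1}s^{j-2}|g^{(j)}(s)|<\infty\quad(0\leq j\leq4).
\]
Its topology is given by these five seminorms and all $C^j$ norms on compact intervals.

A \emph{ground state} is a pair $(\omega,\varphi)$, where $\omega>0$ and $\varphi\in H^1\cap L^\infty$ is a positive radial solution of
\begin{align}\label{sp}
-\Delta\varphi+\omega\varphi+f(\varphi)=0.
\end{align}
No minimizing property is required. The function $\varphi$ is smooth, decays exponentially and satisfies $\varphi'(r)<0$ for $r=|x|>0$, see \cite{GNN}. The linearized operator, acting on doubled functions $\boldsymbol u={}^t(u\ \bar u)$, is
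\[
\cH=\sigma_3(-\Delta+\omega+W),\qquad W=g(\varphi^2)+g'(\varphi^2)\varphi^2(1+\sigma_1),
\]
where $\sigma_1,\sigma_3$ are Pauli matrices. We also put $L_-=-\Delta+\omega+g(\varphi^2)$ and $L_+=L_-+2g'(\varphi^2)\varphi^2$. The eigenvalues of $\cH$ in $(0,\omega)$ are the \emph{internal modes}. We write $k$ for the number of eigenvalues in the open upper half plane, counted with multiplicity.

If $L_+$ has no radial kernel, $\varphi$ lies on a smooth curve $\omega\mapsto\varphi_\omega$ of ground states, and we set $q(\omega)=\|\varphi_\omega\|_{L^2}^2$. If also $L_+$ has just one negative eigenvalue, the sign of $q'$ decides orbital stability \cite{GSS}. For $q'>0$, nearby solutions should split into a soliton and a free wave. This line of work began with \cite{SW,BP}. The result in $H^1(\R^3)$, with any number of internal modes, is due to Bambusi \cite{Ba} and Cuccagna \cite{Cu}; see also \cite{CM22}. For $q'<0$, such behavior can be expected only on a center stable manifold. The cubic equation, which has no internal mode, is treated in \cite{Sch,Be12,NS12a}. Maeda and Yamazaki \cite{MY} treated general $g$, for radial solutions and one internal mode.

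For general $g$, all these theorems are conditional. They exclude embedded eigenvalues and threshold resonances. When there are internal modes, they also require nonresonance conditions and the nonlinear Fermi Golden Rule (FGR), which goes back to \cite{Si}. Such hypotheses are believed to be generic \cite{CMi,CM22}, but the survey \cite{CM21} records proofs only in very special situations. Our main result dispenses with all of them for generic $g$. Given a ground state $(\omega_*,\varphi_*)$, put
\[
T_{\theta,y}u=e^{\im\theta}u(\cdot-y),\qquad \dd(u)=\inf_{\theta,y}\|u-T_{\theta,y}\varphi_*\|_{H^1}.
\]

\begin{theorem}\label{thm:main}
There is a residual set $\mathcal G_0\subset\mathcal G$ such that, for $g\in\mathcal G_0$, all but at most countably many ground states $(\omega_*,\varphi_*)$ have the following property. The operator $L_+$ has no radial kernel, and there are $\delta,C>0$ and a $C^1$ submanifold $\cM\subset H^1$ of codimension $k$ satisfying (i)--(iii), where $u(t)$ solves \eqref{NLS} with $u(0)=u_0$.
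\begin{enumerate}
\item[(i)] $\cM$ is invariant under all $T_{\theta,y}$ and under the forward flow. It contains $\varphi_\omega$ for $\omega$ near $\omega_*$.
\item[(ii)] If $u_0\notin\cM$, then $\dd(u(t))\geq\delta$ for some $t\geq0$ in the lifespan of $u$.
\item[(iii)] If $u_0\in\cM$, then $\epsilon:=\sup_{t\geq0}\dd(u(t))\leq C\dd(u_0)$. Moreover there are $\omega_+>0$, $v_+\in\R^3$, $\eta_+\in H^1$ and $C^1$ functions $\theta,y$ such that
\begin{equation}\label{asym}
\begin{gathered}
|\omega_+-\omega_*|+|v_+|+\|\eta_+\|_{H^1}\leq C\epsilon,\\
\lim_{t\to\infty}\big\|u(t)-T_{\theta(t),y(t)}\big(e^{\frac\im2v_+\cdot x}\varphi_{\omega_+}\big)-e^{\im t\Delta}\eta_+\big\|_{H^1}=0.
\end{gathered}
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The case $k=1$ gives the conclusion of \cite[Theorem 1.1]{MY} without radial symmetry and without its hypotheses (H1)--(H4). For $k=0$ the set $\cM$ is open. Thus, for generic $g$, all but countably many orbitally stable ground states are asymptotically stable.
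\end{remark}

\begin{remark}
The exceptional ground states cannot be removed. For $g(s)=-s+s^2$ there is a curve of ground states, $0<\omega<3/16$, on which $L_+$ has one negative eigenvalue and no radial kernel, and $q\to\infty$ at both ends \cite{KOPV}. So every nearby $g$ has such an arc on which $q$ attains an interior minimum, at $\omega_*$ say. There $L_+\geq0$ on $\varphi_*^\perp$, hence $k=0$. An open $\cM$ would contain $s\varphi_*$ for some $s<1$ close to $1$, and \eqref{asym} would contradict mass conservation.

On the other hand, we do not know whether the restriction on $g$ is needed. It remains open whether (i)--(iii) hold for every $g$ under (A1) below alone.
\end{remark}

We now list explicit conditions on $(\omega_*,\varphi_*)$ that imply (i)--(iii).
\begin{itemize}
\item[(A1)] $L_+$ has no radial kernel, and $q'(\omega_*)\neq0$.
\item[(A2)] $\cH$ has no eigenvalue in $(\omega_*,\infty)$, and $\cH F=\omega_*F$ has no nonzero solution tending to $0$ at infinity.
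\end{itemize}
There are then finitely many internal modes \cite{CPV}. Let $\lambda=(\lambda_1,\dots,\lambda_n)$ list the distinct ones, and let $\mathcal Y_\ell$ be the space of complex spherical harmonics of degree $\ell$.
\begin{itemize}
\item[(A3)] For each $j$, $\ker(\cH-\lambda_j)=\{\xi_j(r)Y\mid Y\in\mathcal Y_{\ell_j}\}$ for some $\ell_j\geq0$ and some $\R^2$-valued $\xi_j$.
\end{itemize}
To state our substitute for the FGR, put $Y_+=(x_1+\im x_2)/r$, so that $Y_+^\ell\in\mathcal Y_\ell$. Consider formal series
\[
V={}^t(V^1\ V^2)=\boldsymbol\varphi_*+\sum_{d\geq1}\zeta^dV_d,\qquad \zeta=e^{-\im\lambda_jt},\qquad V_1=\xi_jY_+^{\ell_j},
\]
where $V_d$ is a radial function times $Y_+^{d\ell_j}$. The doubled equation $\im\partial_tV=\sigma_3(-\Delta+\omega_*+g(V^1V^2))V$, expanded by Taylor's formula, becomes
\begin{align}\label{formal}
(\cH-d\lambda_j)V_d+\sigma_3G_d=0\qquad(d\geq2).
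\end{align}
Here $G_d$ is the coefficient of $\zeta^d$ in $g(V^1V^2)V$, computed with $V_d,V_{d+1},\dots$ set to zero. The \emph{order} $N_j\leq\infty$ of $\lambda_j$ is the least integer such that the equations \eqref{formal} with $2\leq d\leq N_j$ have no exponentially decaying solution.
\begin{itemize}
\item[(A4)] There is an integer $N\geq2$ such that $N_j\leq N$ for all $j$, and $\bm\cdot\lambda\notin\{0,\omega_*\}$ for all $\bm\in\Z^n$ with $0<|\bm|:=\sum|m_j|\leq2N$.
\end{itemize}

Theorem \ref{thm:main} is the combination of the next three results.

\begin{theorem}\label{thm:mfd}
Assume (A1), and let $\epsilon_0>0$. There are $\delta,C>0$ and a $C^1$ submanifold $\cM$ of codimension $k$ such that (i) and (ii) hold, and $\sup_{t\geq0}\dd(u(t))\leq C\dd(u_0)<\epsilon_0$ for $u_0\in\cM$.
\end{theorem}

\begin{theorem}\label{thm:cond}
Assume (A1)--(A4). There are $\epsilon_0,C>0$ such that every forward global solution with $\epsilon:=\sup_{t\geq0}\dd(u(t))<\epsilon_0$ satisfies \eqref{asym}.
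\end{theorem}

\begin{theorem}\label{thm:gen}
For $g$ in a residual subset of $\mathcal G$, all but at most countably many ground states satisfy (A1)--(A4).
\end{theorem}

\begin{remark}
Theorems \ref{thm:mfd} and \ref{thm:cond} hold for radial solutions with the same proofs, with $y=v_+=0$ and with (A3), (A4) imposed only on the radial modes. In the setting of \cite{MY} the nonresonance condition is then automatic, and their FGR hypothesis (H4) says that $N_1$ is the \emph{least} integer above $\omega_*/\lambda_1$. We need only $N_1<\infty$. This covers the degenerate FGR mentioned in a remark of \cite{MY}. With several modes, (A4) involves no mixed radiation coefficient, and only one vector in each eigenspace.
\end{remark}

We comment on the proofs. Theorem \ref{thm:mfd} is proved with invariant cones, a form of the Hadamard method used in \cite{BJ,NS12b,MY}. The division into a manifold theorem and a conditional theorem follows \cite{MY}.

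For Theorem \ref{thm:cond} we use the refined profiles of Cuccagna and Maeda \cite{CM22}, continued past the first radiating harmonic. We recover each radiation coefficient by testing the equation against a damped generalized eigenfunction. As in Cuccagna and Mizumachi \cite{CMi}, the orbital bound takes the place of a sign computation.

For Theorem \ref{thm:gen} we perturb $g$ at the values that $\varphi^2$ takes far from the origin. In this region everything is governed by explicit exponentials, and so the variation of each degeneracy condition can be computed. Parametric transversality, as in \cite{Sm}, finishes the proof.

Some of the hypotheses were known in other settings. Embedded eigenvalues are removed by perturbing the potential in \cite{CPV}, and Kim \cite{Kim} recently excluded nonthreshold ones for pure powers. Genericity of the FGR was studied for small Klein--Gordon waves in \cite{BC}, for a point nonlinearity in \cite{KKS}, and for a range of powers on the line in \cite{CM24}. The FGR has also been verified in particular models, for example in \cite{Ma,LPPSS}.

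Sections \ref{sec:mfd}, \ref{sec:cond} and \ref{sec:gen} prove Theorems \ref{thm:mfd}, \ref{thm:cond} and \ref{thm:gen}. We write $(F,G)=\int F\cdot\bar G\,dx$ and $\langle F,G\rangle=\mathrm{Re}(F,G)$. We set $H^s_a=\{F\mid e^{a\langle x\rangle}F\in H^s\}$ and $L^2_a=H^0_a$. A function is \emph{localized} if, for some $a>0$, it lies in $H_a^s$ for all $s$.

\section{Center stable manifolds}\label{sec:mfd}

Throughout this section (A1) is assumed, and $\|\cdot\|$ is the $H^1$ norm.

\subsection{A priori bound}

Let $Q(u)=\frac12\|u\|_{L^2}^2$ and $\Pi_j(u)=\frac12\langle\im\partial_ju,u\rangle$ be the mass and momenta. Let $S$ be the energy plus $\omega_*Q$, and $\mathcal L=-\im(-\Delta+\omega_*+Df(\varphi_*))$. We recall the linear theory \cite{We,GSS,CGNT,CPV}. Since $L_-\geq0$, the squares of the nonzero eigenvalues of $\cH$ are eigenvalues of the self-adjoint operator $L_-^{1/2}L_+L_-^{1/2}$. There is an $e^{t\mathcal L}$-invariant splitting
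\[
H^1=X_0\oplus X_+\oplus X_-\oplus X_e,\qquad X_0=\mathrm{span}_\R\{\im\varphi_*,\ \partial_j\varphi_*,\ \partial_\omega\varphi_\omega,\ \im x_j\varphi_*\}.
\]
The spaces $X_\pm$ have dimension $k$ and are spanned by eigenfunctions of $\mathcal L$ with positive, respectively negative, eigenvalues. The form $S''(\varphi_*)$ is coercive on $X_e$, and $X_e$ is orthogonal to the other summands for this form. The projections onto $X_0$ and $X_\pm$ are pairings with localized functions; we call the latter $P_\pm$. In particular $e^{t\mathcal L}=O(1+t)$ on $\ker P_+$ for $t\geq0$.

Put $P'=1-P_+$. Choose $\tau>0$ and $K\geq1$ such that $A=e^{\tau\mathcal L}$ satisfies
\[
\|A\xi\|\geq5K\|\xi\|\ \text{ on }X_+,\qquad \|A\xi\|\leq\tfrac12\|\xi\|\ \text{ on }X_-,\qquad \|P'\|\,\|A|_{\ker P_+}\|\leq K.
\]
We have $|D^jf(u)|\lesssim|u|^{3-j}+|u|^{5-j}$ for $j\leq3$. So $f$ is $C^1$ from $L^\infty H^1\cap L^2W^{1,6}$ to $L^2W^{1,6/5}$. By the Strichartz estimates \cite{KT} and the implicit function theorem, the flow for $|t|\leq\tau$ is defined and $C^1$ where $\dd$ is small, and $\dd(u(t))\lesssim\dd(u_0)$ for these times. Let $\cU$ be the time $\tau$ map multiplied by $e^{-\im\omega_*\tau}$. It commutes with $T_{\theta,y}$, fixes $\varphi_*$, and $D\cU(\varphi_*)=A$.

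For small $\dd(u)$, the implicit function theorem gives
\[
u=T_u(\varphi_*+\psi(u)),\qquad T_u=T_{\theta(u),y(u)},\qquad\|\psi(u)\|\sim\dd(u),
\]
where $\psi(u)$ has no component along $\im\varphi_*$ and $\partial_j\varphi_*$. The functions $\theta$, $y$ and $P_\pm\psi$ are $C^1$. Put $w=P_+\psi$. Below, $o(1)$ refers to $\dd\to0$. Since $D(P_\pm\psi)(\varphi_*)=P_\pm$,
\begin{align}\label{step}
P_\pm\psi(\cU u)=AP_\pm\psi(u)+o(1)\dd(u).
\end{align}

\begin{lemma}\label{lem:apriori}
There is $\delta_2>0$ with the following property. If $u_j=\cU^ju_0$ satisfies $\dd(u_j)\leq\delta_2$ for $j\leq m$, then
\[
\max_{j\leq m}\dd(u_j)\lesssim\dd(u_0)+\max_{j\leq m}\|w(u_j)\|.
\]
If $\dd(u_j)\leq\delta_2$ for all $j\geq0$, then $\sup_j\dd(u_j)\lesssim\dd(u_0)$.
\end{lemma}

\begin{proof}
Let $D=\max_{j\leq m}\dd(u_j)$ and $\psi_j=\psi(u_j)$. Conservation of $Q$ and $\Pi$ bounds $\langle\psi_j,\varphi_*\rangle$ and $\langle\psi_j,\im\nabla\varphi_*\rangle$ by $C(\dd(u_0)+D^2)$. These numbers determine the $X_0$ component of $\psi_j$. By \eqref{step}, $\|P_-\psi_j\|\lesssim\dd(u_0)+o(1)D$. Finally,
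\[
\tfrac12\langle S''(\varphi_*)\psi_j,\psi_j\rangle+o(1)D^2=S(u_0)-S(\varphi_*)=O(\dd(u_0)^2).
\]
Coercivity on $X_e$ gives $D\lesssim\dd(u_0)+\max\|w(u_j)\|+o(1)D$, which is the first claim. For the second, let $D=\sup_j\dd(u_j)$. By \eqref{step}, $\|w(u_j)\|\leq\frac12\|w(u_{j+1})\|+o(1)D$, so $\sup\|w(u_j)\|=o(1)D$.
\end{proof}

\subsection{Construction and regularity}

For a tangent vector $\xi$ at $u$, put $\xi^+=P_+T_u^{-1}\xi$ and $\xi'=P'T_u^{-1}\xi$. Define the cone $\mathcal K_u=\{\|\xi'\|\leq\|\xi^+\|\}$. The operators $T=T_{\theta,y}$ are isometries, and $P_+T-P_+$ and $TP_+-P_+$ tend to $0$ in norm as $(\theta,y)\to0$. Hence $\tilde\xi=D\cU(u)\xi$ satisfies
\begin{align}\label{cone0}
\tilde\xi^+=A\xi^++o(1)\|\xi\|,\qquad\|\tilde\xi'\|\leq K\|\xi'\|+o(1)\|\xi\|.
\end{align}
Also $Dw(u)\xi=\xi^++o(1)\|\xi\|$, because $P_+$ annihilates $\im\varphi_*$ and $\nabla\varphi_*$. It follows that
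\begin{align}
\xi\in\mathcal K_u\ &\Longrightarrow\ \tilde\xi\in\mathcal K_{\cU u}\ \text{ and }\ \|\tilde\xi^+\|\geq4K\|\xi^+\|,\label{cone1}\\
\xi\notin\mathcal K_u\ &\Longrightarrow\ \|\tilde\xi'\|\leq2K\|\xi'\|.\label{cone2}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:mfd}]
Let $\rho\ll\delta_2$, and let $B$ be the open ball of radius $\rho$ in $X_+$. For $p\in\ker P_+$ with $\|p\|<\rho$ and $h\in2B$, put $u_j=\cU^j(\varphi_*+p+h)$ and $w_j(h)=w(u_j)$. Define
\[
U_m(p)=\{h\in2B\mid w_j(h)\in B\text{ for }0\leq j\leq m\}.
\]
By Lemma \ref{lem:apriori} and induction, $\dd(u_j)\lesssim\rho$ on $U_m(p)$ for $j\leq m+1$.

We claim that $w_m:U_m(p)\to B$ is a diffeomorphism. For $m=0$ this holds because $w_0=h+o(\rho)$ and $Dw_0=1+o(1)$. Assume it for $m$, and put $\Xi=w_{m+1}\circ w_m^{-1}$. We have $X_+\subset\mathcal K_{u_0}$, so \eqref{cone1} keeps the derivatives of $u_j$ in $h$ inside the cones. Then \eqref{cone0} gives $D\Xi=A+o(1)$, and \eqref{step} gives $\Xi(0)=o(\rho)$. Thus $\Xi$ is a diffeomorphism onto a set containing $\overline B$, and $\Xi^{-1}:\overline B\to B$ has Lipschitz constant at most $1/2$. This proves the claim. It also shows that $\overline{U_{m+1}}\subset U_m$ and $\mathrm{diam}\,U_m\lesssim2^{-m}$.

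So $\bigcap_mU_m(p)$ is a single point $G(p)$. The zero $G_m(p)$ of $w_m$ in $U_m(p)$ is $C^1$ in $p$, and $G_m\to G$ uniformly.

Next we show that $G$ is $C^1$. For $\dot p\neq0$, the $m$-th iterate of $\dot p+DG_m(p)\dot p$ lies in $\ker Dw$, hence outside the cone. By \eqref{cone1}, so do all earlier iterates. Therefore $DG_m$ is bounded, and by \eqref{cone2} the $j$-th iterate has norm $\lesssim(2K)^j\|\dot p\|$ for $j\leq m$. Take any sequences $p_i\to p$ and $m_i\to\infty$, and put $H_i=DG_{m_i}(p_i)$. For each fixed $j$, continuity of $D\cU^j$ gives
\[
\limsup_{i\to\infty}\big\|D\cU^j(\varphi_*+p+G(p))(1+H_i)\big\|\leq C(2K)^j.
\]
Since $H_i-H_{i'}$ takes values in $X_+$, \eqref{cone1} yields $\limsup_{i,i'}\|H_i-H_{i'}\|\leq C2^{-j}$ for every $j$. Thus $H_i$ converges. As the sequences were arbitrary, $DG_m$ converges uniformly on compact sets to a continuous limit. Hence $G\in C^1$.

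For $\delta_1\ll\rho$, let $\mathcal T$ be the set of $u_0$ with $\dd(u_0)<\delta_1$ and $\sup_{t\geq0}\dd(u(t))\leq\delta_2$. By Lemma \ref{lem:apriori}, $\sup_t\dd(u(t))\leq C\dd(u_0)$ on $\mathcal T$. Moreover, for $\|p+h\|<\delta_1$, the point $\varphi_*+p+h$ lies in $\mathcal T$ if and only if $h=G(p)$. By symmetry, $\mathcal T$ is a $C^1$ submanifold of codimension $k$.

Take $\delta\ll\min(\delta_1,\epsilon_0)$, and let $\cM$ be the union of the forward orbits of $\mathcal T\cap\{\dd<\delta\}$. Then $\cM\subset\mathcal T$, and $\cM$ is open in $\mathcal T$ by continuity of the backward flow. Property (i) is clear. A solution with $\dd<\delta$ throughout its forward lifespan is global and starts in $\cM$. This is (ii).
\end{proof}

\section{Conditional asymptotic stability}\label{sec:cond}

\subsection{The radial equation}

Let $(\omega,\varphi)$ be a ground state, $\Lambda>0$ and $Y\in\mathcal Y_\ell$. For $F=r^{-1}\bff(r)Y$, the equation $\cH F=\Lambda F$ reads
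\begin{align}\label{ode}
\bff''=\big(\ell(\ell+1)r^{-2}+\omega-\Lambda\sigma_3+W\big)\bff.
\end{align}
The Wronskian $[\bff,\tilde\bff]=\bff\cdot\tilde\bff'-\bff'\cdot\tilde\bff$ is a symplectic form on the four-dimensional solution space. The \emph{regular} solutions, those which are $O(r^{\ell+1})$ at $0$, form a Lagrangian plane.

Since $W$ decays exponentially, standard asymptotic theory \cite{CL} gives a basis with
\[
\bff_j^\pm=e^{\pm\kappa_jr}(e_j+o(1))\quad(r\to\infty),\qquad\kappa_1=\sqrt{\omega-\Lambda},\quad\kappa_2=\sqrt{\omega+\Lambda},
\]
where $e_1,e_2$ is the standard basis of $\C^2$. For $\Lambda=\omega$, the functions $e^{\pm\kappa_1r}$ are replaced by $r^{\ell+1}$ and $r^{-\ell}$. Each basis element agrees with a solution for $W=0$ up to an exponentially small relative error, and the same holds for derivatives. We call $\bff_2^-$ the \emph{fast} solution. If a source of size $O(e^{\sigma r})$ is added to \eqref{ode}, variation of constants gives a solution near infinity of size $O(e^{(\sigma+\varepsilon)r})$, for any $\varepsilon>0$.

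\begin{lemma}\label{lem:fred}
Suppose that $\Lambda>\omega$ is not an eigenvalue, and put $\kappa=\sqrt{\Lambda-\omega}$. The bounded regular solutions are the multiples of a real solution $\mathbf s=\sin(\kappa r+\vartheta)e_1+o(1)$. The function $\Psi=\sigma_3r^{-1}\mathbf sY$ satisfies $\cH^*\Psi=\Lambda\Psi$. For small $a>0$ and $s\geq0$, on functions with angular part $Y$, the map $\cH-\Lambda:H_a^{s+2}\to H_a^s$ is injective with range $\{G\mid(G,\Psi)=0\}$.
\end{lemma}

\begin{proof}
The bounded solutions are those with $[\bff,\bff_2^-]=0$, and $\bff_2^-$ is not regular. So they meet the regular plane in a line, which is not spanned by $\bff_2^-$. This gives $\mathbf s$, and $\cH^*=\sigma_3\cH\sigma_3$ gives the equation for $\Psi$. Injectivity is clear, and the range is orthogonal to $\Psi$.

Conversely, given $G\in H^s_a$, the inhomogeneous equation has a solution that is regular at $0$. It also has a solution in $H_a^{s+2}$ near infinity, obtained by integrating the oscillating component from infinity. Their difference $\mathbf h$ solves \eqref{ode}, and $[\mathbf h,\mathbf s]$ is a multiple of $(G,\Psi)$. The three-dimensional space $\{[\cdot,\mathbf s]=0\}$ is spanned by the regular solutions and $\bff_2^-$. So if $(G,\Psi)=0$, the two solutions can be matched.
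\end{proof}

Choose a localized $\chi$ with angular part $Y$, real radial part, and $(\chi,\Psi)=1$. Since $\Psi$ is orthogonal to the discrete spectral subspace of $\cH$, we can take $\chi$ in the continuous one. We use the same radial part for all unit vectors $Y\in\mathcal Y_\ell$. Then
\begin{align}\label{iso}
(F,c)\mapsto(\cH-\Lambda)F-c\chi\quad\text{is an isomorphism }H_a^{s+2}\times\C\to H_a^s
\end{align}
on functions with angular part $Y$. With $\chi$ fixed, it remains an isomorphism under small changes of $\omega$, $\Lambda$ and $W$, and its inverse depends smoothly on them. For $-\Lambda$ we use $\sigma_1\chi$, since $\sigma_1\cH\sigma_1=-\cH$.

\subsection{Refined profile}

In the rest of this section we assume (A1)--(A4). We write $\cH_\omega$ for the linearization at $\varphi_\omega$, and $\cH=\cH_{\omega_*}$. Each $\lambda_j$ is simple among functions with a fixed angular part, so $\lambda_j(\omega)$ and $\xi_j[\omega]$ are smooth near $\omega_*$.

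Let $z=(z_1,\dots,z_n)\in\prod_j\mathcal Y_{\ell_j}$. A \emph{polynomial} will mean a polynomial in $z,\bar z$ with coefficients smooth in $\omega$. It has \emph{charge} $\bm\in\Z^n$ if replacing each $z_j$ by $e^{\im\alpha_j}z_j$ multiplies it by $e^{\im\bm\cdot\alpha}$. Let $\mathbf 1_j$ be the $j$-th unit vector of $\Z^n$.

We use indices $\iota=(\bm,Y)$, where $|\bm|\leq N$, the frequency $\Lambda_\iota:=\bm\cdot\lambda(\omega_*)$ satisfies $|\Lambda_\iota|>\omega_*$, and $Y$ runs through a real orthonormal basis of spherical harmonics. Let $\chi_\iota$ and, for $\Lambda_\iota>0$, $\Psi_\iota$ be the functions above for $\cH$, $\Lambda_\iota$ and $Y$. By (A4),
\begin{align}\label{dual}
(\chi_{\iota'},\Psi_\iota)=\delta_{\iota\iota'}\quad\text{whenever }\Lambda_{\iota'}=\Lambda_\iota>0.
\end{align}

\begin{proposition}\label{prop:rp}
There exist the following polynomials:
\begin{itemize}
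\item $\phi[\omega,z]$, with localized coefficients, such that
$\boldsymbol\phi=\boldsymbol\varphi_\omega+\sum_j(\xi_j[\omega]z_j+\sigma_1\xi_j[\omega]\bar z_j)+O(|z|^2)$;
\item $\tilde\theta,\tilde\omega\in\R$ and $\tilde y,\tilde v\in\R^3$, of charge $0$ and of size $O(|z|^2)$;
\item $\tilde z_j=-\im\lambda_j(\omega)z_j+O(|z|^3)$, of charge $\mathbf 1_j$;
\item finitely many scalars $c_\iota=O(|z|^2)$, where $c_{(\bm,Y)}$ has charge $\bm$ and $c_{(-\bm,Y)}=-\overline{c_{(\bm,Y)}}$.
\end{itemize}
They can be chosen so that, for $(\omega,z)$ near $(\omega_*,0)$, the function
\[
R:=\big(-\Delta+\omega+\tilde\theta+\im\tilde y\cdot\nabla+\tfrac12\tilde v\cdot x\big)\phi+f(\phi)-\im D\phi\,(\tilde\omega,\tilde z)
\]
and the vector $c=(c_\iota)$ satisfy, for some $a>0$,
\begin{align}\label{rp}
\Big\|\sigma_3\boldsymbol R-\sum_\iota c_\iota\chi_\iota\Big\|_{H^2_a}\lesssim|z|^{N+1},\qquad |z|^N\lesssim|c|.
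\end{align}
\end{proposition}

\begin{proof}
The terms of degree $0$ and $1$ in $R$ vanish. We proceed by induction on the degree, from $2$ to $N$. Take a monomial of charge $\bm$, and let $F$ be its coefficient in $\boldsymbol\phi$. Its coefficient in $\sigma_3\boldsymbol R$ is $(\cH_\omega-\bm\cdot\lambda(\omega))F+G$, plus the corrections listed below. Here $G$ is already known, is localized, and involves finitely many spherical harmonics. By (A2) and (A4), there are four cases.

If $\bm=0$, the coefficients of $\tilde\theta,\tilde y,\tilde\omega,\tilde v$ add an arbitrary element of the generalized kernel of $\cH_\omega$. We use it to cancel the corresponding part of $G$, and solve for $F$ in the spectral complement.

If $\bm=\pm\mathbf 1_j$, the coefficient of $\tilde z_j$, or of its conjugate, adds an arbitrary element of $\ker(\cH_\omega\mp\lambda_j(\omega))$. We argue in the same way.

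For the other $\bm$ with $|\bm\cdot\lambda|<\omega_*$, the operator $\cH_\omega-\bm\cdot\lambda(\omega)$ is invertible.

If $|\bm\cdot\lambda|>\omega_*$, we use \eqref{iso} to determine $F$ and the coefficients of the $c_{(\bm,Y)}$.

In every case the solution is localized, smooth in $\omega$, and unique. By uniqueness the construction commutes with rotations and with $F\mapsto\sigma_1\bar F$. This gives the reality conditions and the first bound in \eqref{rp}.

For the second bound, fix $j$ and set $\omega=\omega_*$. Let $V_d(z_j)$ and $\Gamma_d(z_j)$ be the parts of $\boldsymbol\phi$ and of $\sum c_\iota\chi_\iota$ that are holomorphic of degree $d$ in $z_j$ and free of the other variables. Every monomial in $\tilde\theta,\tilde y,\tilde\omega,\tilde v$, in $\overline{\tilde z}$, and in the nonlinear part of $\tilde z$ contains a conjugate variable. Hence
\[
(\cH-d\lambda_j)V_d+\sigma_3G_d=\Gamma_d,
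\]
with $G_d$ as in \eqref{formal}. By the definition of $N_j$, the map $\Gamma:=\Gamma_{N_j}$ does not vanish at $Y_+^{\ell_j}$.

We claim that $\Gamma(z_j)\neq0$ for all $z_j\neq0$. Suppose otherwise. Since $\mathcal Y_{\ell_j}$ is irreducible, we can rotate $z_j$ so that its component along $Y_+^{\ell_j}$ is nonzero. Decompose $z_j=\sum_{|m|\leq\ell_j}z^{(m)}$ by the weight for rotations about the $x_3$ axis. By equivariance and homogeneity, $\Gamma(\sum_m\zeta^{\ell_j-m}z^{(m)})=0$ for $|\zeta|=1$. This expression is a polynomial in $\zeta$, so it vanishes at $\zeta=0$. That is a contradiction.

Thus $|\Gamma(z_j)|\gtrsim|z_j|^{N_j}$. Every other monomial of charge $N_j\mathbf 1_j$ is $O(|z|^2|z_j|^{N_j})$. So $|c|\gtrsim|z_j|^{N_j}\geq|z_j|^N$ near $(\omega_*,0)$.
\end{proof}

\subsection{Modulation and dispersive estimate}

Let $u$ and $\epsilon$ be as in Theorem \ref{thm:cond}. Put $\Phi=e^{\frac\im2v\cdot x}\phi[\omega,z]$. Let $P_0$ be the spectral projection of $\mathcal L$ onto the sum of $X_0$ and the internal modes. The implicit function theorem gives $C^1$ functions $\theta,y,\omega,v,z$ of $t$ such that
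\[
u=T_{\theta,y}(\Phi+\eta),\qquad P_0\eta=0,\qquad|\omega-\omega_*|+|v|+|z|+\|\eta\|_{H^1}\lesssim\epsilon.
\]
Define the modulation errors $\bfe=(e_\theta,e_y,e_\omega,e_v,e_z)$ by
\[
\bfe=\big(\dot\theta-\omega-\tilde\theta-\tfrac14|v|^2-\tfrac12\tilde y\cdot v,\ \ \dot y-v-\tilde y,\ \ \dot\omega-\tilde\omega,\ \ \dot v-\tilde v,\ \ \dot z-\tilde z\big).
\]
Substitution into \eqref{NLS} gives
\begin{align}\label{eta}
\im\partial_t\eta=(-\Delta+\dot\theta+\im\dot y\cdot\nabla)\eta+Df(\varphi_*)\eta+\mathcal N+e^{\frac\im2v\cdot x}R+\mathcal B\bfe,
\end{align}
where
\[
\mathcal N=f(\Phi+\eta)-f(\Phi)-Df(\varphi_*)\eta,\qquad \mathcal B\bfe=e_\theta\Phi+\im e_y\cdot\nabla\Phi-\im D\Phi\,(e_\omega,e_v,e_z).
\]
For $0\leq s\leq1$, both $Df(\Phi+s\eta)-Df(\varphi_*)$ and $D^2f(\Phi+s\eta)\nabla\Phi-D^2f(\varphi_*)\nabla\varphi_*$ are $O(\epsilon)$ in $L^{3/2}$. So H\"older's inequality gives
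\[
\|\mathcal N\|_{L^{6/5}}\lesssim\epsilon\|\eta\|_{L^6},\qquad\|\mathcal N\|_{W^{1,6/5}}\lesssim\epsilon\|\eta\|_{W^{1,6}}.
\]

Put $b_0=\dot\theta-\omega_*$ and $b=\dot y$, so that $|b_0|+|b|\lesssim\epsilon+|\bfe|$. Multiply \eqref{eta} by $-\im$ and apply $P_0$. At $(\omega,v,z)=(\omega_*,0,0)$, the map $-\im\mathcal B$ is an isomorphism onto $\mathrm{Ran}\,P_0$. The $\chi_\iota$ lie in the continuous subspace, and $|z|^{N+1}\lesssim\epsilon|c|$. Hence $|\bfe|\lesssim(\epsilon+|\bfe|)\|\eta\|_{L^6}+\epsilon|c|$, and so
\begin{align}\label{mod}
|\bfe|\lesssim\epsilon(\|\eta\|_{L^6}+|c|),\qquad|b_0|+|b|\lesssim\epsilon.
\end{align}
The doubled form of \eqref{eta} is therefore
\begin{equation}\label{beta}
\begin{gathered}
\im\partial_t\bet=(\cH+b_0\sigma_3+\im b\cdot\nabla)\bet+\sum_\iota c_\iota\chi_\iota+\mathbf F,\\
\|\mathbf F\|_{W^{1,6/5}}\lesssim\epsilon(\|\eta\|_{W^{1,6}}+|c|).
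\end{gathered}
\end{equation}

For a polynomial $p$ of charge $\bm$, put
\[
\mathcal Dp=\tilde\omega\,\partial_\omega p+D_zp\,\tilde z+\im\,\bm\cdot\lambda(\omega)\,p.
\]
Then $\mathcal Dp$ has the same charge, and its order of vanishing at $z=0$ is higher by at least two. Let $c_\iota^l=\mathcal D^lc_\iota$. Fix $T<\infty$, take all time norms over $(0,T)$, and set
\[
X=\epsilon+\|\eta\|_{L^2W^{1,6}}+\sum_\iota\sum_{l=0}^N\|c_\iota^l\|_{L^2}<\infty.
\]
Constants will not depend on $T$ or $u$. We write $o_\epsilon(1)$ for a quantity that tends to $0$ with $\epsilon$, with the same uniformity.

\begin{lemma}\label{lem:osc}
We have $\|c^l_\iota\|_{L^2}\leq o_\epsilon(1)X$ for $1\leq l\leq N$, and
\begin{align}\label{osc}
\|\im\dot c_\iota-\Lambda_\iota c_\iota\|_{L^2}\leq o_\epsilon(1)X.
\end{align}
\end{lemma}

\begin{proof}
Drop the index $\iota=(\bm,Y)$, and put $\nabla_t=\partial_t+\im\,\bm\cdot\lambda(\omega(t))$. Then $\nabla_tc^l=c^{l+1}+O(|\bfe|)$, and $\|\bfe\|_{L^2}\lesssim\epsilon X$ by \eqref{mod}. Since $c^N=O(|z|^{N+1})$, \eqref{rp} gives $\|c^N\|_{L^2}\lesssim\epsilon X$. For $1\leq l<N$ we integrate by parts. The boundary terms are $O(\epsilon^4)$, so
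\[
\|c^l\|_{L^2}^2=\int_0^T\nabla_tc^{l-1}\,\overline{c^l}\,dt+O(\epsilon X^2)\lesssim X\|c^{l+1}\|_{L^2}+\epsilon X^2.
\]
Downward induction proves the first claim. Then \eqref{osc} follows from the equation for $c^0$ and $|\omega-\omega_*|\lesssim\epsilon$.
\end{proof}

We use the Strichartz estimate of Beceanu \cite[Corollary 1.8]{Be11}. Suppose that $\cH$ has no eigenvalue or resonance in $(-\infty,-\omega_*]\cup[\omega_*,\infty)$, and that $b_0,b$ are real and small in $L^\infty$. Then solutions of $\im\partial_tZ=(\cH+b_0\sigma_3+\im b\cdot\nabla)Z+F$ satisfy
\begin{align}\label{stz}
\|Z\|_{L^2L^6}\lesssim\|Z\|_{L^\infty L^2}+\|F\|_{L^2L^{6/5}}+\|P_{\rm d}Z\|_{L^2L^6},
\end{align}
where $P_{\rm d}$ is the projection onto the discrete spectrum. This form on $(0,T)$ follows from the cited one by a time cutoff. The spectral hypothesis is a consequence of (A2): a purely outgoing or incoming regular solution of \eqref{ode} has zero Wronskian with its conjugate, so it decays.

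\begin{lemma}\label{lem:X}
We have $X\lesssim\epsilon+\|c\|_{L^2}$.
\end{lemma}

\begin{proof}
Since $P_0\eta=0$, only the components in $X_\pm$ contribute to $P_{\rm d}\bet$. By \eqref{beta}, each of them solves $\dot w=\pm\mu w+O(\epsilon\|\eta\|_{W^{1,6}}+|c|)$ with $\mu>0$, and $|w|\lesssim\epsilon$. Integrate backward from $T$ for the upper sign, and forward from $0$ for the lower sign. This gives $\|w\|_{L^2}\lesssim\epsilon+\epsilon X+\|c\|_{L^2}$.

Now apply \eqref{stz} to $\bet$, and then to $\nabla\bet$. In the second application the extra terms $(\nabla W)\bet$ and $P_{\rm d}\nabla\bet$ are controlled by $\|\eta\|_{L^2L^6}$. We get $\|\eta\|_{L^2W^{1,6}}\lesssim\epsilon+\epsilon X+\|c\|_{L^2}$, and Lemma \ref{lem:osc} completes the proof.
\end{proof}

\subsection{Decay of the internal modes}

\begin{lemma}\label{lem:fgr}
For $0<\nu<1$,
\[
\|c\|_{L^2}^2\leq\big(o_\nu(1)+C_\nu o_\epsilon(1)\big)X^2+C_\nu\epsilon X,
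\]
where $o_\nu(1)$ depends only on $\nu$ and tends to $0$ with it.
\end{lemma}

\begin{proof}
By conjugation it suffices to bound $c_\iota$ when $\Lambda:=\Lambda_\iota>\omega_*$. Write $\Psi=\Psi_\iota={}^t(\psi_1\ \psi_2)$ and $\kappa^2=\Lambda-\omega_*$. Then $\psi_2$ is a Schwartz function. Outside a ball, $\psi_1$ is the sum of a Schwartz function and of an outgoing and an incoming solution of $(\Delta+\kappa^2)\psi=0$. Hence
\[
\psi_1=\sum_\pm(-\Delta-\kappa^2\mp\im0)^{-1}h_\pm
\]
for some Schwartz functions $h_\pm$. Define $\Psi^\nu$ by replacing $\im0$ with $\im\nu$ and leaving $\psi_2$ unchanged. It is a Schwartz function, and $\Psi^\nu\to\Psi$ pointwise and boundedly as $\nu\to0$. Moreover
\begin{gather*}
E^\nu:=(\cH^*-\Lambda)\Psi^\nu=(E_++E_-)e_1+W\sigma_3(\Psi^\nu-\Psi),\\
E_\pm=\pm\im\nu(-\Delta-\kappa^2\mp\im\nu)^{-1}h_\pm=-\nu\int_0^\infty e^{-\nu s}e^{\pm\im s(\Delta+\kappa^2)}h_\pm\,ds.
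\end{gather*}
The free dispersive estimate gives
\begin{align}\label{out}
\int_0^\infty\|e^{\pm\im\tau\Delta}E_\pm\|_{L^\infty}\,d\tau\lesssim\nu\int_0^\infty\!\!\int_0^\infty e^{-\nu s}\langle\tau+s\rangle^{-3/2}\,d\tau\,ds\lesssim\nu^{1/2}.
\end{align}

The first component of \eqref{beta} has the form
\[
\im\partial_t\eta=(-\Delta+\dot\theta+\im\dot y\cdot\nabla)\eta+F_1+F_2,\qquad\|F_1\|_{L^2L^1}\lesssim X,\quad\|F_2\|_{L^2L^{6/5}}\lesssim\epsilon X.
\]
The propagator of its linear part, from time $s$ to time $t$, is $e^{\im(t-s)\Delta}$ composed with a phase and a translation. To estimate $(\eta(t),E_+)$, we use Duhamel's formula \emph{backward from $T$}. By the free Strichartz estimates, $\eta(T)$ and $F_2$ contribute at most $C_\nu(\epsilon+\epsilon X)$ in $L^2(0,T)$. The contribution of $F_1$ is bounded by
\[
\int_t^T\|F_1(s)\|_{L^1}\|e^{\im(s-t)\Delta}E_+\|_{L^\infty}\,ds,
\]
which is $O(\nu^{1/2}X)$ in $L^2(0,T)$ by \eqref{out}. For $E_-$ we argue in the same way, forward from $0$. Since $W\sigma_3(\Psi^\nu-\Psi)\to0$ in $L^{6/5}$, we obtain
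\begin{align}\label{Enu}
\|(\bet,E^\nu)\|_{L^2}\leq o_\nu(1)X+C_\nu(\epsilon+\epsilon X).
\end{align}

Now let $\alpha=(\bet,\Psi^\nu)$, so that $|\alpha|\leq C_\nu\epsilon$ and $\|\alpha\|_{L^2}\leq C_\nu X$. By \eqref{beta} and \eqref{mod},
\[
\im\dot\alpha-\Lambda\alpha=\sum_{\iota'}c_{\iota'}(\chi_{\iota'},\Psi^\nu)+(\bet,E^\nu)+\beta,\qquad\|\beta\|_{L^2}\leq C_\nu\epsilon X.
\]
Multiply by $\bar c_\iota$ and integrate over $(0,T)$. After an integration by parts, \eqref{osc} bounds the left side by $C_\nu o_\epsilon(1)X^2$. If $\Lambda_{\iota'}\neq\Lambda$, integrating $\frac{d}{dt}(c_{\iota'}\bar c_\iota)$ and using \eqref{osc} gives $|\int_0^Tc_{\iota'}\bar c_\iota\,dt|\leq o_\epsilon(1)X^2$. By \eqref{dual}, the terms with $\Lambda_{\iota'}=\Lambda$ add up to $\|c_\iota\|_{L^2}^2+o_\nu(1)X^2$. The lemma now follows from \eqref{Enu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
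Choose first $\nu$ and then $\epsilon_0$ small. Lemmas \ref{lem:X} and \ref{lem:fgr} give $X\lesssim\epsilon$, uniformly in $T$. (If there is no internal mode, Lemma \ref{lem:X} is enough.) By \eqref{rp}, $|z|^N\in L^2(0,\infty)$. As $\dot z$ is bounded, $z(t)\to0$.

By \eqref{eta}, $T_{\theta,y}\eta$ solves the free Schr\"odinger equation with a source in $L^2((0,\infty),W^{1,6/5})$. So $T_{\theta,y}\eta-e^{\im t\Delta}\eta_+\to0$ in $H^1$ for some $\eta_+$ with $\|\eta_+\|_{H^1}\lesssim\epsilon$. In particular $\|\eta(t)\|_{L^6}\to0$, and hence
\begin{align*}
Q(u_0)&=Q(\varphi_{\omega(t)})+Q(\eta_+)+o(1),\\
\Pi(u_0)&=-\tfrac12v(t)\,Q(\varphi_{\omega(t)})+\Pi(\eta_+)+o(1).
\end{align*}
Since $q'(\omega_*)\neq0$, the first identity shows that $\omega(t)$ converges. The second then shows that $v(t)$ converges. This proves \eqref{asym}.
\end{proof}

\section{Genericity of the assumptions}\label{sec:gen}

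\subsection{Transversality}

Let $\mathcal X$ be the space of real $g\in C^\infty([0,\infty))$ with $g(0)=0$, with locally uniform convergence of all derivatives. It is separable and metrizable, and $\mathcal G\subset\mathcal X$ continuously. We consider sets $B$ of tuples $(g,\omega,\varphi,p)$, where $(\omega,\varphi)$ is a ground state for $g$ and $p\in\R^m$ is an auxiliary variable. We call $B$ \emph{negligible} if, for $g$ outside a meager subset of $\mathcal G$, the section $B_g$ is at most countable. A countable union of negligible sets is negligible.

We regard the tuples as points of $\mathcal X\times\R\times H^2_{a,\rm rad}\times\R^m$, with real $\varphi$ and small rational $a>0$. By splitting $B$ into countably many parts, we may let $a$ depend on the point. A map on this space is called \emph{smooth} if its derivatives in $(\omega,\varphi,p)$, and along directions $h\in C_c^\infty(0,\infty)$ in $g$, exist and are jointly continuous. A variation $(\delta g,\delta\varphi)=(h,\psi)$, with $\omega$ fixed, is \emph{admissible} if
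\[
L_+\psi+h(\varphi^2)\varphi=0.
\]

\begin{lemma}\label{lem:trans}
Suppose that, near each of its points, $B$ lies in the zero set of a smooth map $F$ with values in $\R^{m+1}$. Suppose that the differential of $F$ at that point, restricted to admissible variations and variations of $p$, is onto. Then $B$ is negligible.
\end{lemma}

\begin{proof}
Let $F_0\in L^2_{a,\rm rad}$ be the left side of \eqref{sp}. Its derivative in $\varphi$ is $L_+$, which is Fredholm of index $0$. The cokernel is zero or is spanned by a radial solution $Z$ of $L_+Z=0$. Since $\varphi$ is strictly decreasing, $\int h(\varphi^2)\varphi Z\,dx\neq0$ for some $h$. So the differential of $(F_0,F)$ is onto, and its partial differential in $(\omega,\varphi,p)$ is Fredholm of index $0$.

Choose directions $h_1,\dots,h_s$ that account for the cokernel of this partial differential. By Lyapunov--Schmidt reduction, the nearby zeros of $(F_0,F)$ correspond to the zeros of a smooth map $\tilde F(g,\sigma)\in\R^s$, $\sigma\in\R^s$, whose differential along $h_1,\dots,h_s$ is invertible. Fix a small closed neighborhood $\mathcal C\times K$ with $K$ compact. The set of $g\in\mathcal C$ for which $\tilde F(g,\cdot)$ has a degenerate zero in $K$ is closed. By Sard's theorem, it meets each affine space $g+\mathrm{span}\{h_i\}$ locally in a null set. So its intersection with $\mathcal G$ is nowhere dense in $\mathcal G$. For the other $g\in\mathcal C$ there are finitely many zeros in $K$. By separability, countably many such neighborhoods cover $B$.
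\end{proof}

\subsection{The linear assumptions}

To check the rank condition at a given ground state, we rescale so that $\omega=1$. Then $\varphi=c_*r^{-1}e^{-r}(1+O(e^{-r}))$ with $c_*>0$, and this expansion can be differentiated. Take $0\leq\gamma\in C_c^\infty(-1,1)$, and put
\[
\gamma_R=\gamma(r-R),\qquad\beta_R=\gamma_R''-2\gamma_R',\qquad\hat\gamma(\nu)=\int\gamma(r)e^{-\nu r}\,dr.
\]
By choosing $\gamma\neq0$ with small support, we ensure that $\hat\gamma\neq0$ at the finitely many $\nu$ that occur in each argument.

For large $R$ let $\psi_R=\gamma_R\varphi$. Since $\varphi'<0$, the formula $h_R(\varphi^2)=-L_+\psi_R/\varphi$ defines $h_R\in C_c^\infty(0,\infty)$. The variation $(h_R,\psi_R)$ is admissible, and from now on $\delta$ denotes the derivative along it. A direct computation gives
\begin{align}\label{hR}
h_R(\varphi^2)=\gamma_R''+2\Big(\frac1r+\frac{\varphi'}\varphi\Big)\gamma_R'-2g'(\varphi^2)\varphi^2\gamma_R=\beta_R+O(e^{-R}),
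\end{align}
together with all derivatives in $r$. Under $s=\varphi(r)^2$, the operator $s\partial_s$ becomes $\frac{\varphi}{2\varphi'}\partial_r$, and $\varphi/\varphi'=-\frac r{r+1}+O(e^{-r})$. Therefore
\begin{equation}\label{dW}
\begin{aligned}
\delta W&=\beta_R-\frac{r\beta_R'}{2(r+1)}(1+\sigma_1)+O(e^{-R}),\\
\delta L_+&=\beta_R-\frac{r\beta_R'}{r+1}+O(e^{-R}).
\end{aligned}
\end{equation}
All these functions are supported in $|r-R|<1$.

Put $I_R(\bff,\tilde\bff)=\int\bff\cdot\delta W\,\tilde\bff\,dr$. Suppose that $\bff=e^{-\kappa r}(e_i+o(1))$ and $\tilde\bff=e^{-\tilde\kappa r}(e_j+o(1))$, and let $\nu=\kappa+\tilde\kappa\in\C$. Integration by parts gives
\begin{align}\label{IR}
I_R(\bff,\tilde\bff)=e^{-\nu R}\Big[\big(\delta_{ij}-\tfrac\nu2\big)\nu(\nu-2)\hat\gamma(\nu)+o(1)\Big]\qquad(R\to\infty).
\end{align}
The leading coefficient is nonzero unless $\nu\in\{0,2\}$.

\begin{lemma}\label{lem:A1}
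The ground states that violate (A1) form a negligible set.
\end{lemma}

\begin{proof}
Let $P$ be a polynomial in $r$. By \eqref{dW}, up to an error $O(e^{-5R/2})$,
\begin{equation}\label{PQ}
\begin{gathered}
\int e^{-2r}P^2\,\delta L_+\,dr=\int\gamma_Re^{-2r}(J''-2J')\,dr,\\
\text{where }J=P^2+(\partial_r-2)\Big(\frac{rP^2}{r+1}\Big).
\end{gathered}
\end{equation}

Suppose that $L_+Z=0$ with $Z\neq0$ radial, normalized by $rZ=e^{-r}(1+O(e^{-r}))$. Let $F$ be the simple radial eigenvalue of $L_+$ near $0$. Then $\delta F$ is a positive multiple of $\int(rZ)^2\delta L_+\,dr$. For $P=1$ we have $J''-2J'=4r^{-2}+O(r^{-3})$. So $\delta F\neq0$ for large $R$, and Lemma \ref{lem:trans} applies with $m=0$.

If there is no radial kernel, take $F=\langle L_+^{-1}\varphi,\varphi\rangle$, which equals $-q'/2$ at ground states. With $Z=L_+^{-1}\varphi$, we have
\[
\delta F=2\langle Z,\psi_R\rangle-\langle\delta L_+Z,Z\rangle.
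\]
Here $rZ=c_*e^{-r}(P+O(e^{-r}))$, where $P=\frac12(r+1)+p_0$ for some constant $p_0$. For this $P$, $J''-2J'=r-\frac32+2p_0+O(r^{-2})$. So \eqref{PQ} gives
\[
\delta F=4\pi c_*^2\int\gamma_Re^{-2r}\big(\tfrac52+O(r^{-2})\big)\,dr\neq0
\]
for large $R$, and Lemma \ref{lem:trans} applies again.
\end{proof}

\begin{lemma}\label{lem:lin}
Outside a negligible set, ground states have the following properties.
\begin{enumerate}
\item[(a)] The fast solution is not regular, for any $\Lambda>0$ and $\ell\geq0$.
\item[(b)] (A2) holds.
\item[(c)] (A3) holds, and $\bm\cdot\lambda\notin\{0,\omega\}$ for all $\bm\in\Z^n\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each part we may fix the angular momenta, and discard the sets already shown to be negligible. Let $\mathbf r_1,\mathbf r_2$ be the regular solutions of \eqref{ode} with $\mathbf r_i=r^{\ell+1}(e_i+o(1))$ at $0$. These solutions and $\bff_2^-$ solve Volterra equations, so they depend smoothly on $(g,\omega,\varphi,\Lambda)$. For $\Lambda=\omega$, a contraction argument near infinity gives a smooth choice of $\bff_1^-$. If $\bff$ is normalized at infinity and $\mathbf r$ at $0$, then $\delta[\bff,\mathbf r]=I_R(\bff,\mathbf r)$.

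(a) Take $p=\Lambda$ and $F=([\bff_2^-,\mathbf r_1],[\bff_2^-,\mathbf r_2])$. We must show that, at a zero of $F$, every nonzero real regular solution $\mathbf r$ has $I_R(\bff_2^-,\mathbf r)\neq0$ for some $R$. Since $[\bff_2^-,\mathbf r]=0$, the solution $\mathbf r$ has no $\bff_2^+$ component. Its leading term at infinity therefore gives $\nu=\kappa_2\pm\kappa_1$ or $\nu=2\kappa_2$ in \eqref{IR}.

We always have $2\kappa_2>2$. For $\Lambda<1$ we have $0<\kappa_2\pm\kappa_1<2$. For $\Lambda=1$ we have $\kappa_2\pm\kappa_1=\sqrt2$, and \eqref{IR} holds with an extra power of $R$. For $\Lambda>1$ the numbers $\kappa_2\pm\kappa_1$ are not real, and the leading term is a nonzero multiple of $e^{-\kappa_2R}\sin(|\kappa_1|R+\mathrm{const})$. In all cases $I_R\neq0$ for suitable large $R$.

(b) By (a) there is no eigenvalue in $(\omega,\infty)$. For $\Lambda=\omega$, the solutions with $\bff/r\to0$ form the Lagrangian plane spanned by $\bff_1^-$ and $\bff_2^-$. Take $m=0$ and $F=\det([\bff_i^-,\mathbf r_j])_{i,j}$. At a zero of $F$, by (a), the two planes meet in a line. It is spanned by a solution $\bff$ that equals $r^{-\ell}e_1$ up to an exponentially small error. In bases of the two planes that begin with $\bff$, only the $(2,2)$ entry of the matrix is nonzero. So $\delta F$ is a nonzero multiple of $I_R(\bff,\bff)$. By \eqref{dW}, up to an exponentially small error,
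\[
I_R(\bff,\bff)=\int\gamma_R\,(\partial_r^2+2\partial_r)\Big[r^{-2\ell}+\partial_r\frac{r^{1-2\ell}}{2(r+1)}\Big]dr.
\]
The factor multiplying $\gamma_R$ is a rational function with a pole at $r=-1$. It is therefore asymptotic to a nonzero multiple of a power of $r$. Thus $\delta F\neq0$ for large $R$.

(c) By (a), for each $\ell$ and each $\Lambda\in(0,\omega)$ there is at most a line of decaying regular solutions. Such a solution can be taken real and normalized by $\bff=e^{-\kappa_1r}(e_1+o(1))$. If $F={}^t(F^1\ F^2)$ is the corresponding eigenfunction, then
\[
\Lambda(\sigma_3F,F)=\big(L_-(F^1-F^2),F^1-F^2\big)>0.
\]
So the eigenvalue is algebraically simple for a fixed angular part. It extends to a smooth function $\lambda_j(g,\omega,\varphi)$, and $\delta\lambda_j$ is a positive multiple of $I_R(\bff,\bff)$. By \eqref{IR}, $\delta\lambda_j$ is asymptotic to a nonzero multiple of $e^{-2\sqrt{1-\lambda_j}R}$. Hence distinct eigenvalues have linearly independent differentials on admissible variations.

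Suppose that the same eigenvalue occurs for $\ell\neq\ell'$, with solutions $\bff$ and $\tilde\bff$. The free decaying solution is $e^{-\kappa_1r}\big(1+\frac{\ell(\ell+1)}{2\kappa_1r}+O(r^{-2})\big)$. Therefore
\[
\frac{I_R(\bff,\bff)}{I_R(\tilde\bff,\tilde\bff)}=1+\frac{\ell(\ell+1)-\ell'(\ell'+1)}{\kappa_1R}+O(R^{-2}).
\]
This is not constant in $R$, so the two differentials are again independent.

Now let $p$ list the eigenvalues concerned. Let $F$ consist of the functions $p_j-\lambda_j$ and one more function. We take for it first $\lambda_1-\lambda_2$, for two different angular momenta, and then $\bm\cdot\lambda$ or $\bm\cdot\lambda-\omega$, for distinct eigenvalues. Lemma \ref{lem:trans} applies in each of these countably many cases.
\end{proof}

\subsection{The order of an internal mode}

\begin{proposition}\label{prop:order}
Among the ground states with properties (a)--(c), those with an internal mode of infinite order form a negligible set.
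\end{proposition}

\begin{proof}
Let $\lambda$ now denote one such mode, with angular momentum $\ell$, and let $\omega=1$. All $V_d$ in \eqref{formal} exist and decay exponentially. By (b) and (c) they are unique, so their radial parts are real.

\emph{Step 1: the dominant tail.} Write $V_d=\varphi\,\rho_d(r)Y_+^{d\ell}$, and put
\[
\mu_d=\limsup_{r\to\infty}r^{-1}\log|\rho_d(r)|.
\]
Then $\mu_d<1$ for all $d$, and $\mu_1=1-\sqrt{1-\lambda}>0$ by (a). So $\mu:=\max_d\mu_d/d$ exists and is positive. Since $s^jg^{(j)}(s)=O(s)$ as $s\to0$ for every $j\geq0$, we have
\[
G_d=O\big(\varphi^3e^{(d\mu+\varepsilon)r}\big)\qquad\text{for every }\varepsilon>0.
\]

Suppose that $\mu_d=d\mu$. The function $r\varphi\rho_d$ solves \eqref{ode}, with $\Lambda=d\lambda$ and a source of size $O(e^{(d\mu-3+\varepsilon)r})$. So it differs by $O(e^{(d\mu-2)r})$ from a homogeneous solution, whose exponential rate must be $d\mu-1\in(-1,0)$. The only basis solution with a rate in this interval is $\bff_1^-$, for $d\lambda<1$. Hence $\mu=(1-\sqrt{1-d\lambda})/d$. The right side is strictly increasing in $d$, so the maximum is attained at a single index $d_*$. We conclude that
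\begin{align}\label{tail}
\rho_{d_*}=e^{d_*\mu r}(A_*e_1+o(1))\ \text{ with }A_*\neq0,\qquad\mu_d<d\mu\ \text{ for }d\neq d_*.
\end{align}

\emph{Step 2: the obstruction.} Fix $M=jd_*$ with $j\in\mathbb N$ and $M\lambda>1$, and take $a<\mu$ small. For parameters near the given ones, consider the system
\begin{align}\label{ext}
(\cH-d\lambda)V_d+\sigma_3G_d=\Gamma_d\chi_d\qquad(1\leq d\leq M).
\end{align}
Here $G_1=0$, and $V_1$ is normalized by a linear condition. The unknown $\Gamma_d\in\R$ is present only when $d\lambda>1$, and then $\chi_d$ is as in \eqref{iso}.

The system is triangular. By the simplicity of $\lambda$, by (c) and by \eqref{iso}, it determines $\lambda$, $V_d\in H_a^2$ and $\Gamma_d$ as smooth functions of $(g,\omega,\varphi)$. An exponentially decaying solution of \eqref{formal} automatically lies in $H^2_a$, by the description of the solutions of \eqref{ode}. So $\Gamma_M$ vanishes at all nearby ground states for which this mode has infinite order. By Lemma \ref{lem:trans} with $F=(p-\lambda,\Gamma_M)$, it remains to show that $\delta\Gamma_M\neq0$ for some $R$.

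Let $K_d$ be the coefficient of $\zeta^d$ in the variation of $g(V^1V^2)V$ with all $V_e$, $e\geq1$, held fixed. Differentiate \eqref{ext}. The first $M-1$ equations bound $\delta\lambda$ and $\delta V_d$, $d<M$, by $\sum_{d<M}\|K_d\|_{L^2_a}$. Pair the last equation with the function $\Psi$ of Lemma \ref{lem:fred} for $\Lambda=M\lambda$ and $Y=Y_+^{M\ell}$. This gives
\begin{align}\label{dGamma}
\delta\Gamma_M=(\sigma_3K_M,\Psi)+O\Big(\sum_{d<M}\|K_d\|_{L^2_a}\Big),
\end{align}
with a constant independent of $R$.

\emph{Step 3: the variation.} Write $V^i=\varphi(1+t_i)$, so that ${}^t(t_1\ t_2)=\sum_d\zeta^d\rho_dY_+^{d\ell}$. The part of $K_d$ that comes from $\psi_R$ is $O(\varphi^3e^{(d\mu+\varepsilon)r})$, which is too small to matter below. The part that comes from $h_R$ is the coefficient of $\zeta^d$ in $h_R(V^1V^2)V$. Taylor's formula can be written as $h(s(1+t))=\sum_{i}t^i\binom{s\partial_s}ih(s)$. So, as formal series,
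\[
h_R(V^1V^2)V^1=\varphi\sum_{i,i'\geq0}t_1^i\,t_2^{i'}\binom{D+1}{i}\binom D{i'}h_R(\varphi^2),\qquad D=\frac\varphi{2\varphi'}\partial_r,
\]
and similarly for the second component. Every $K_d$ is supported in $|r-R|<1$. By \eqref{hR} and \eqref{tail}, $\|K_d\|_{L^2_a}\lesssim e^{(d\mu-1+a)R}$. Since $a<\mu$, the error in \eqref{dGamma} is $o(e^{(M\mu-1)R})$.

The function $K_M$ involves products of components of $\rho_{d_1},\dots,\rho_{d_i}$ with $d_1+\dots+d_i=M$. By \eqref{tail}, every such product is $o(e^{M\mu r})$, except the $j$-th power of the first component of $\rho_{d_*}$. Also $D=-\frac12\partial_r$ up to $O(1/R)$. Hence the first component of $K_M$ is
\[
\varphi\,e^{M\mu r}\,Y_+^{M\ell}\Big[A_*^j\binom{1-\partial_r/2}{j}\beta_R+o(1)\Big],
\]
and the second is $O(\varphi e^{M\mu r})$. Recall that $\Psi=r^{-1}(\sin(\kappa r+\vartheta)e_1+o(1))Y_+^{M\ell}$, with $\kappa=\sqrt{M\lambda-1}>0$. Put $\nu=1-M\mu-\im\kappa$. Integrating by parts, we find for a real constant $C_*\neq0$
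\[
\delta\Gamma_M=C_*\,\mathrm{Im}\Big[e^{\im\vartheta-\nu R}\binom{1-\nu/2}{j}\,\nu(\nu-2)\,\hat\gamma(\nu)\Big]+o\big(e^{(M\mu-1)R}\big).
\]
The polynomial $\binom{1-\nu/2}{j}\nu(\nu-2)$ has only real zeros, and $\nu$ is not real. So $\delta\Gamma_M\neq0$ for suitable large $R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:gen} and \ref{thm:main}]
Remove the negligible sets of Lemmas \ref{lem:A1} and \ref{lem:lin} and of Proposition \ref{prop:order}. Every remaining ground state satisfies (A1)--(A3), has no relation $\bm\cdot\lambda\in\{0,\omega\}$ with $\bm\neq0$, and has finitely many internal modes, all of finite order. So it satisfies (A4) for $N$ large. This proves Theorem \ref{thm:gen}. For such a ground state, apply Theorem \ref{thm:mfd} with the $\epsilon_0$ of Theorem \ref{thm:cond}. This gives Theorem \ref{thm:main}.
\end{proof}

\end{document}
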